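\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\Beta}{\mathrm{Beta}}
\newcommand{\GL}{\mathrm{GL}}

\title[The Lyapunov spectrum of a random hopping model]{The exact Lyapunov spectrum of a two-dimensional random hopping model}
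\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we compute the whole zero-energy Lyapunov spectrum, in the limit of large width, of a nearest neighbour Hamiltonian on the honeycomb lattice whose hoppings are complex beta variables. The answer is expressed through the Newtonian potential of a periodic chain of point charges in $\R^3$. It gives the exact boundary between the insulating and the metallic phase, the localization length in the former, and the density of Lyapunov exponents at zero in the latter. This density diverges logarithmically at one point of the phase diagram. The proof rests on explicit stationary measures on complex Grassmannians, whose masses solve the two-dimensional Toda equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lyapunov spectra of wide strips and the question of exact solvability}

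A wave equation with random coefficients on a cylinder of circumference $W$ can be solved row by row, by multiplying independent random matrices. The Lyapunov exponents $\gamma_1\ge\dots\ge\gamma_W$ of the product determine the localization length
\begin{equation}\label{xi}
\xi_W:=\big(\min_k|\gamma_k|\big)^{-1},
\end{equation}
whose behaviour as $W\to\infty$ is the usual criterion for a metal--insulator transition in two dimensions. For spatially extended systems one expects $\gamma_k$ to approach a function of $k/W$ \cite{Rue,EW}. Two questions arise.
\begin{itemize}
\item[(A)] Is there a short-range model with quantum interference for which this function can be computed?
\item[(B)] Can a transition between bounded and unbounded $\xi_W$ be located exactly in such a model?
\end{itemize}

Full Lyapunov spectra are known for rotation invariant matrices, since the work of Newman \cite{New} (see also \cite{For}), and recently for the multichannel Schr\"odinger equation with matrix-valued noise \cite{Gra}. In these models all channels are coupled to each other, so that the transverse direction has no geometry. There are also solvable examples of width one, such as \cite{MTW}. For local matrices with positive entries the problem is that of non-intersecting directed polymers. Their free energy was predicted by the replica method in \cite{Kar,EK}, and we refer to \cite{BL,MSK,DL} for recent work. Positive weights, however, produce no interference.

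\subsection{Random hopping in the chiral unitary class}

A Hamiltonian with complex hoppings on a bipartite lattice, and no on-site potential, belongs to the chiral unitary class AIII. Gade and Wegner \cite{GW} predicted that such a system can be metallic at zero energy in two dimensions. A transition to an insulator occurs when some bonds are made much stronger than the others. It has been studied numerically \cite{MDH,KGM} and by a renormalization group analysis of vortices \cite{KOPM}, whose fixed point lies outside the controlled regime. In terms of transfer matrices, the exponents are observed to form a band, and the transition takes place when an edge of the band crosses zero \cite{Xiao}.

We answer (A) and (B) for a model in this class. To our knowledge, the limiting Lyapunov spectrum had not been computed before, even heuristically, for a short-range two-dimensional Hamiltonian with random complex hoppings.

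\section{Setup and results}

\subsection{The model}

For $\alpha,\beta>0$ with $\alpha+\beta<1$, let $\Beta(\alpha,\beta)$ be the law on $\C$ with density
\begin{equation}\label{beta}
\frac{|\zeta|^{2\alpha-2}|1-\zeta|^{2\beta-2}}{\pi\,\mathsf g(\alpha)\,\mathsf g(\beta)\,\mathsf g(1-\alpha-\beta)},\qquad \mathsf g(y):=\frac{\Gamma(y)}{\Gamma(1-y)} .
\end{equation}
Fix $a,b,c>0$ with $a+b+c=1$, set $s:=a+b$, and fix $h\in\R^3$. Let $B_{i,j}$, $(i,j)\in\Z/W\Z\times\Z$, be independent $\Beta(a,b)$ variables. We join the white vertex $(i,j)$ of a honeycomb cylinder to the black vertices $(i,j)$, $(i-1,j)$ and $(i,j+1)$, with hopping amplitudes
\[
e^{h_1}w_1,\quad e^{h_2}w_2,\quad e^{h_3}w_3,\qquad (w_1,w_2,w_3):=\frac{(B_{i,j},\,1-B_{i,j},\,-1)}{|B_{i,j}|+|1-B_{i,j}|+1}.
\]
Thus the $w$'s are the sides of independent random triangles, and $h$ is the anisotropy. The amplitudes in the reverse direction are the complex conjugates, which defines a bounded self-adjoint operator. We allow a flux $\theta$ through the cylinder. On the black sublattice the zero-energy equation reads
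\begin{equation}\label{wave}
e^{h_3}\psi_{j+1}(i)=e^{h_1}B_{i,j}\,\psi_j(i)+e^{h_2}(1-B_{i,j})\,\psi_j(i-1),\qquad \psi_j(i+W)=e^{\mathrm i\theta}\psi_j(i).
\end{equation}
Let $\gamma_1\ge\dots\ge\gamma_W$ be its Lyapunov exponents. The white sublattice has the opposite exponents.

\subsection{A periodic Newtonian potential}

For $y\in\R$ and $v\ge0$ set $r_n:=\sqrt{(y+n)^2+v^2}$ and
\[
V(y,v):=\frac12\sum_{n\in\Z}\Big(\frac1{r_n}-\frac1{1+|n|}\Big),\qquad S(y,v):=\frac12\lim_{N\to\infty}\sum_{|n|\le N}\frac{y+n}{r_n}.
\]
The function $V$ is the potential of Ooguri and Vafa \cite{OV}, and $S$ is its stream function: $S_v=vV_y$ and $S_y=-vV_v$. We write $V(y):=V(y,0)$, which equals $-\frac12(\log\mathsf g)'(y)$ plus a constant on $(0,1)$.

The points $q_1=0$, $q_2=c$, $q_3=c+a$ cut $\R/\Z$ into arcs of lengths $c,a,b$. For $(p,v)\in\R/\Z\times(0,\infty)$ we set $V_j:=V(p-q_j,v)$, $S_j:=S(p-q_j,v)$ and
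\begin{equation}\label{XY}
X:=V_2-V_1,\qquad \rho:=1+S_2-S_1,\qquad Y:=V_1-V_3 .
\end{equation}
Let $\bS:=\R\times(0,1)$ and $P_0:=(0,s)$.

\begin{lemma}\label{hodo}
The map $(p,v)\mapsto(X,\rho)$ is an analytic diffeomorphism onto $\bS\setminus\{P_0\}$. The functions $p$ and $v^2$ extend analytically to $\partial\bS$, where $v=0$ and $\partial_\rho(v^2)\neq0$. The line $\rho=0$ corresponds to $p\in(0,c)$ and the line $\rho=1$ to $p\in(c,1)$. As $P\to P_0$ we have $v(P)\to\infty$ and $v(P)\le \log(1/|P-P_0|)$.
\end{lemma}

We may therefore regard $Y$ as a continuous function of $(X,\rho)\in\overline\bS$, with $Y(P_0)=0$. It is finite, except that $Y(X_*,1)=-\infty$ for $X_*:=V(a)-V(b)$.

\subsection{Results}

In both statements the flux $\theta$ may depend on $W$ in an arbitrary way.

\subsubsection*{The Lyapunov spectrum}

\begin{theorem}\label{main}
If $W\to\infty$ and $k/W\to\rho\in[0,1]$, then
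\[
\gamma_k\longrightarrow h_1-h_3+Y(h_1-h_2,\rho).
\]
\end{theorem}

\subsubsection*{The phase diagram}

\begin{theorem}\label{phase}
Let $J:=[\,Y(h_1-h_2,1),\,Y(h_1-h_2,0)\,]$ and $\|h\|:=\max_{i,j}|h_i-h_j|$.
\begin{itemize}
\item[(i)] We have $\lim_{W\to\infty}\xi_W^{-1}=\operatorname{dist}(h_3-h_1,J)$.
\item[(ii)] Suppose that $h_3-h_1$ is in the interior of $J$ and $\|h\|\ne0$. Then there is a unique $(p,v)$ with $v>0$ such that $h_1+V_1=h_2+V_2=h_3+V_3$. The limit of $W^{-1}\sum_k\delta_{\gamma_k}$ has a continuous density near $0$, whose value at $0$ is
\[
\nu(h)=\frac{v\,(X_p^2+X_v^2)}{|X_pY_v-X_vY_p|}\in(0,\infty).
\]
\item[(iii)] As $\|h\|\to0$,
\[
\nu(h)\sim\frac{\sin\pi c}{2\pi\sin\pi a\,\sin\pi b}\,\log\frac1{\|h\|}.
\]
\end{itemize}
\end{theorem}

\begin{rem}
The phase boundary is the set where $2h_j-(\log\mathsf g)'(\{p-q_j\})$ does not depend on $j$, for some $p$. Here $\{\cdot\}$ is the fractional part. For $a=b=c=1/3$ and $h_1=h_2$, the transition is at $e^{h_3-h_1}=3\sqrt3$. On the lattice without disorder it is at $e^{h_3-h_1}=2$.
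\end{rem}

\subsection{Scope of the result, open problems and related work}

\subsubsection*{What is not proved}
The words metallic and insulating refer here to the criterion \eqref{xi}, in which the length of the cylinder goes to infinity first. We do not compute the conductance of a square sample, and we say nothing about non-zero energies. By (i), $\lim\xi_W$ diverges with exponent $1$ at the transition. This transition is driven by anisotropy, as in \cite{Xiao}, and should not be confused with the one simulated in \cite{KGM}.

\subsubsection*{The beta polymer}
When $B_{i,j}$ is an ordinary beta variable, \eqref{wave} is the recursion of Barraquand and Corwin \cite{BC}, whose stationary version was studied in \cite{BRS}. Section \ref{edges} uses the complex form of the same beta identities.

\subsubsection*{The Toda equation}
The determinants \eqref{wron} below were found by Derkachov, Kazakov and Olivucci \cite{DKO} as values of two-dimensional fishnet integrals, using a completeness relation which is assumed there. They were related to periods of Calabi--Yau varieties in \cite{DKLNP} and to the Toda equation in \cite{LS}. We need an inhomogeneous version for integrals over Grassmannians, and we prove it directly. Solving the continuum Toda equation with axisymmetric harmonic functions is an idea of Ward \cite{War}.

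\subsection{Organization of the paper}

Section \ref{stat} describes the stationary measures and treats $\gamma_1$ and $\gamma_W$, which are much simpler than the other exponents. Section \ref{limit} deduces both theorems from two exact equations at finite $W$. These are proved in Section \ref{todasec}. The appendices contain a lemma on periods and the computations on $V$ and $S$.

\medskip
\noindent{\bf Notational convention.}
We set $X=h_1-h_2$, $t=x+\mathrm i\theta=WX+\mathrm i\theta$ and $z=e^t$, and we assume $W\ge3$. Let $\cE_z$ be the space of sequences with $f(i+W)=zf(i)$. Writing $\psi_j(i)=e^{j(h_1-h_3)-iX}f_j(i)$, we get $\gamma_k=h_1-h_3+\lambda_k$, where the $\lambda_k$ are the exponents of independent copies of
\[
T:\cE_z\to\cE_z,\qquad (Tf)(i):=B_if(i)+(1-B_i)f(i-1).
\]
We set $\Lambda_k:=\lambda_1+\dots+\lambda_k$. This is a subharmonic function of $t\in\C/2\pi\mathrm i\Z$, as the decreasing limit of $2^{-j}\E\log\|\wedge^k(T_{2^j}\cdots T_1)\|$. We write $\ddb=\frac14(\partial_x^2+\partial_\theta^2)$ and $\delta^2u_k:=u_{k+1}-2u_k+u_{k-1}$.

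The sign $\doteq$ denotes equality up to a non-zero constant and powers of the twists $z$ involved, or of their moduli. In identities between algebraic volume forms, these factors do not depend on any real exponent. \emph{Generic} $z$ means all but finitely many.

We often integrate $|\text{rational volume form}|^2$ times real powers of moduli of rational functions, over varieties which depend algebraically on $z$. Near a generic $z$, resolution of singularities makes the integrand locally monomial, simultaneously in $z$. Hence convergence is equivalent to finitely many strict linear inequalities on the exponents, which do not depend on $z$. When they hold, the integral is smooth in $z$ and in the exponents, and logarithms of non-zero rational functions are integrable.

\section{Stationary measures and the two extreme exponents}\label{stat}

\subsection{Polygons}

A \emph{polygon} of order $K$ and period $n$ is a sequence of row vectors $f(i)\in\C^K$ with $f(i+n)=f(i)M$, for some monodromy $M\in\GL_K$. With $\nabla f(i):=f(i)-f(i-1)$, set
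\[
\Delta_i:=\det\big(f(i-K+1),\dots,f(i)\big),\qquad D_i:=\det\big(\nabla f(i-K+1),\dots,\nabla f(i)\big).
\]
We always require these minors to be non-zero. There is then a unique $n$-periodic operator
\[
Lg(i)=\ell_i\,g(i)+\dots+r_i\,g(i-K)
\]
which kills the coordinates of $f$ and satisfies $L1=1$. Its extreme coefficients are $\ell_i=\pm\Delta_{i-1}/D_i$ and $r_i=\pm\Delta_i/D_i$. Polygons modulo $\GL_K$ are thus identified with such operators.

For $k\le n$ and $z\ne1$, let $\cU_k(z)$ be the variety of those of order $k$ with scalar monodromy $z$. It is a dense open subset of a Grassmannian $\mathrm{Gr}(k,n)$. It carries the volume form
\[
\Omega:=\frac{\dd f(1)\cdots\dd f(n)}{\Delta_1\cdots\Delta_n\;\dd\GL_k},
\]
where $\dd\GL_k$ is the invariant volume form of the group.

In the rest of this section $n=W$. On the Grassmannian of $k$-planes $F\subset\cE_z$ we consider the measure
\begin{equation}\label{mu}
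\mu_k:=\prod_{i=1}^W|\ell_ir_i|^{c}\,|\Omega|^2\doteq\frac{|\dd f/\dd\GL_k|^2}{\prod_i|\Delta_i|^{2s}|D_i|^{2c}},
\end{equation}
and we denote its total mass by $m^{(c)}_k(z)$.

Let $G\subset\cE_{1/z}$ be the annihilator of $\nabla F$, so that $\nabla^\top G$ is the annihilator of $F$. The Pl\"ucker coordinates of $G$ are the complementary ones of $\nabla F$. Those of $\nabla^\top G$ are then $\det\nabla=1-z^{-1}$ times the complementary ones of $F$. The map $f\mapsto\nabla f$ has Jacobian $(\det\nabla)^k$. So, after the reflection $i\mapsto-i$, the measure of $G$ is proportional to \eqref{mu} with $c$ and $s$ exchanged, and
\begin{equation}\label{gale}
m_k^{(c)}(z)\doteq|1-z|^{2(Ws-k)}\,m^{(s)}_{W-k}(z).
\end{equation}

\begin{proposition}\label{furst}
For generic $z$, the measure $\mu_k$ is finite and stationary under $T$. If $f$ has law proportional to $\mu_k$ and is independent of $T$, then
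\begin{equation}\label{Lk}
\Lambda_k=\E\log|\Delta_k(Tf)/\Delta_k(f)|.
\end{equation}
\end{proposition}

\begin{proof}
The case $k=W$ is trivial, so let $k<W$. Define column vectors $e(i)$ by $f(j)e(i)=1$ for $i-k<j\le i$. Applying $L$ to the sequence $1-f(\cdot)e(i)$ gives
\begin{equation}\label{dual}
1-f(i+1)e(i)=1/\ell_{i+1},\qquad 1-f(i-k)e(i)=1/r_i .
\end{equation}
In particular $k$ consecutive $e(i)$ are independent, and $e$ determines $f$. The bilinear equations defining $e$ have Jacobian $\prod\Delta_i(f)$ in $e$ and Jacobian $\doteq\prod\Delta_i(e)$ in $f$. Hence
\[
\dd e\Big/\prod\Delta_i(e)\doteq\dd f\Big/\prod\Delta_i(f)=:\widehat\Omega(f).
\]

Put $f'=Tf$ and let $e'$ be its dual sequence. The pair $(e,f')$ satisfies the $(k-1)W$ equations $f'(j)e(i)=1$, $i-k+2\le j\le i$. Given $e$, they say that $f'(j)$ lies on the line through $f(j-1)$ and $f(j)$. Given $f'$, they say that $e(i)=B_i'e'(i)+(1-B_i')e'(i+1)$ for some $B_i'$. So $(f,B)\mapsto(f',B')$ is birational and $\GL_k$-equivariant. By \eqref{dual},
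\begin{align*}
P_j^+&:=1-f'(j)e(j-1)=\frac{B_j}{\ell_j(f)}=\frac{B'_{j-1}}{\ell_j(f')},\\
P_j^-&:=1-f'(j)e(j+k-1)=\frac{1-B_j}{r_{j+k-1}(f)}=\frac{1-B'_{j+k-1}}{r_{j+k}(f')}.
\end{align*}
Let $\varpi$ be the quotient of $\dd e\,\dd f'$ by the differentials of the $(k-1)W$ equations. Using $P^-$ as coordinate on the lines, in the two possible ways, we find
\[
\varpi\doteq\frac{\widehat\Omega(f)\,\dd B}{\prod r_i(f)}\doteq\frac{\widehat\Omega(f')\,\dd B'}{\prod r_i(f')}.
\]
Note that $\prod r_i\doteq\prod\ell_i$. So the measure $|\varpi|^2\prod|P_j^+|^{2a-2}|P_j^-|^{2b-2}$, taken modulo $\GL_k$, is $\doteq\mu_k\otimes\Beta(a,b)^{\otimes W}$ in both systems of coordinates. The two factors differ only by a power of $|z|$. Hence one step of the chain maps $\mu_k$ to $|z|^{m}\mu_k$ for some $m$.

We turn to finiteness. We have $T=1-\sum_i(1-B_i)\Pi_i$, where $\Pi_if:=\nabla f(i)\mathbf 1_i$ is a projection of rank one. For $z\ne1$ these projections act irreducibly. An irreducible Lie algebra $\mathfrak g$ containing a rank one projection $u\otimes\phi$ is all of $\mathfrak{gl}_W$. Indeed $\{u':u'\otimes\phi\in\mathfrak g\}$ and $\{\phi':u\otimes\phi'\in\mathfrak g\}$ are invariant subspaces, as one sees by decomposing $\mathfrak g$ under $\operatorname{ad}(u\otimes\phi)$.

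The Zariski closures of the sets of $j$-fold products of matrices $T$ increase, and they stabilize to a group. By the above this group is $\GL_W$. So some product $T_j\cdots T_1$ has an almost everywhere positive density. Consequently there is exactly one stationary probability $\mu^*$ on the Grassmannian, and it is equivalent to $\mu_k$.

Take $|z|=1$, $z\neq1$. For every $N$ the measure $\min(\mu_k,N\mu^*)$ is finite and subinvariant. It is thus invariant, and a multiple of $\mu^*$. Hence $\dd\mu_k/\dd\mu^*$ is constant and $\mu_k$ is finite. Finiteness for infinitely many $z$ implies finiteness for generic $z$, and conservation of mass then gives $m=0$.

Finally, $\mu_k$ does not charge proper subvarieties. By Oseledets' theorem, the volume of $\mu_k$-almost every $k$-frame grows at rate $\Lambda_k$. The ergodic theorem gives $\Lambda_k=\E\log(\|\wedge^kTf\|/\|\wedge^kf\|)$. This equals \eqref{Lk} by stationarity, because $\log(|\Delta_k(f)|/\|\wedge^kf\|)$ is integrable.
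\end{proof}

\subsection{The edges of the spectrum}\label{edges}

\begin{proposition}\label{edge}
As $W\to\infty$, $\lambda_1\to Y(X,0)$. If $X\ne X_*$, then $\lambda_W\to Y(X,1)$.
\end{proposition}

\begin{proof}
The estimates below are uniform in $\theta$ and locally uniform in $X$. By subharmonicity we may thus assume that $z$ is generic.

We use two properties of \eqref{beta}. First, $\E\log|\zeta|=V(\alpha+\beta)-V(\alpha)$ for $\zeta\sim\Beta(\alpha,\beta)$. Second, let $\zeta\sim\Beta(\alpha,a'+b')$ and $B'\sim\Beta(a',b')$ be independent. Then a change of variables shows that
\begin{equation}\label{algebra}
\zeta':=B'\zeta+1-B'\sim\Beta(\alpha+b',a')\quad\text{and}\quad\zeta/\zeta'\sim\Beta(\alpha,b')\quad\text{are independent.}
\end{equation}

Under $\mu_1$, the ratios $f(i)/f(i-1)$ are independent $\Beta(p,s)$ variables conditioned on their product being $z$, for any $p\in(0,c)$. We choose $p=p(X,0)$, so that their logarithmic mean is $X$. The local limit theorem on $\C/2\pi\mathrm i\Z$ then shows that any set of at most $2W/3$ ratios has a bounded density with respect to the product law. For a fixed number of ratios this density tends to $1$. By \eqref{Lk} and \eqref{algebra},
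\[
\lambda_1\to-\E\log|\Beta(p,b)|=V(p)-V(p+b)=Y(X,0).
\]

For $\lambda_W$ we may assume $X>X_*$, by the mirror symmetry which exchanges $(a,h_1)$ and $(b,h_2)$. Then $p:=p(X,1)$ lies in $(c,c+a)$. Let $g$ span the annihilator of $F\sim\mu_{W-1}$, and define $g'$ by $T^\top g'=g$. By \eqref{Lk}, $-\lambda_W=\E\log|g'(0)/g(0)|$.

By the discussion preceding \eqref{gale}, $g(i)=G(i+1)-G(i)$. The ratios $\zeta_i=G(i+1)/G(i)$ are independent $\Beta(p-c,c)$ variables, of logarithmic mean $-X$, conditioned on their product being $1/z$. Put $A_i:=1-1/B_i\sim\Beta(b,c)$. Solving for $g'$ gives
\[
\frac{g'(0)}{g(0)}=\frac{Z_W}{B_0(\zeta_0-1)(1-z^{-1}A_1\cdots A_W)},\qquad Z_W:=\sum_{j=0}^{W-1}(\zeta_j-1)\prod_{l<j}\zeta_lA_{l+1}.
\]
Under the product law $\E\log|\zeta A|=X_*-X<0$. So for small $\kappa>0$, the $\kappa$-th moment of the $j$-th term of $Z_W$ is exponentially small in $j$. For $j>W/2$ one sees this by writing $\prod_{l<j}\zeta_l=z^{-1}\prod_{l\ge j}\zeta_l^{-1}$. The $\kappa$-th moment of $z^{-1}A_1\cdots A_W$ is exponentially small too. Moreover $\sup_y\E|1+yA_1|^{-\kappa}<\infty$. Hence all the logarithms involved are uniformly integrable.

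It follows that $Z_W$ converges in law to the unique solution of $1+Z\overset{d}=\zeta(1+AZ)$. By \eqref{algebra}, this solution is $1+Z\sim\Beta(p-c,b+c)$. Therefore
\[
-\lambda_W\to[V(p+b)-V(a)]-[V(c)-V(a)]-[V(p)-V(c)]=-Y(X,1).\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{phase}}\label{limit}

\subsection{The strategy of proof}

When $k$ is of order $W$ we cannot evaluate \eqref{Lk} directly. We show instead that the masses of the $\mu_k$ solve a nonlinear elliptic system in $(t,k)$, and that $\Lambda_k$ solves its linearization. We then pass to the limit with the maximum principle.

Let $\varphi(t):=|2\sinh(t/2)|^{-2c}$, and let $*$ be convolution on $\C/2\pi\mathrm i\Z$ with respect to $\dd x\,\dd\theta/\pi$. Set $\tau_0:=1$ and
\begin{equation}\label{wron}
\tau_k=\tau_k^{(c)}:=(-1)^{k(k-1)/2}\det\big(\partial^i\bar\partial^j\varphi^{*W}\big)_{0\le i,j<k}.
\end{equation}
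These functions are smooth for $t\neq0$. The next statement is proved in Section \ref{todasec}.

\begin{proposition}\label{toda}
For $0\le k\le W$, the function $\tau_k$ is positive, and bounded away from zero near $t=0$. We have
\begin{equation}\label{gale2}
\tau_W=\varphi^W,\qquad \tau_k^{(c)}=|2\sinh(t/2)|^{2(Ws-k)}\,\tau^{(s)}_{W-k}.
\end{equation}
Set $u_k:=\log\tau_k$ and $R_k:=\exp(\delta^2u_k)$. For $0<k<W$,
\begin{align}
\ddb u_k+R_k&=0\qquad(t\ne0),\label{T}\\
\ddb\Lambda_k+R_k\,\delta^2\Lambda_k&=0\qquad(\text{generic }t).\label{L}
\end{align}
\end{proposition}

The candidates for the limits of $u_k/W^2$ and $\Lambda_k/W$ are
\[
U(X,\rho):=\rho I(X)+\int_0^\rho(\rho-\sigma)\log\frac{v(X,\sigma)^2}4\,\dd\sigma,\qquad \Lambda(X,\rho):=\int_0^\rho Y(X,\sigma)\,\dd\sigma,
\]
where
\[
I(X):=\min_{0<p<c}\big[\log\big(\mathsf g(p)\mathsf g(s)\mathsf g(c-p)\big)-(2p-c)X\big].
\]
We also set $\cL:=\partial_X^2+v^2\partial_\rho^2$ and $\chi(X):=\max\big(\E\log|B|,\,\E\log|1-B|-X\big)$. The following is checked in Appendix \ref{appB}.

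\begin{lemma}\label{explicit}
The functions $U$ and $\Lambda$ are continuous on $\overline\bS$, locally Lipschitz in $X$, and vanish for $\rho=0$.
\begin{itemize}
\item[(A)] $U$ is smooth in $\bS$ off the slit $\{0\}\times[s,1)$, and $\widetilde U:=U+(\rho-s)|X|$ is smooth for $s<\rho<1$. Both satisfy $U_{XX}=-v^2$ and $\exp(U_{\rho\rho})=v^2/4$ there. Moreover $U(X,1)=-c|X|$, and $U=-c\rho|X|+\rho(1-\rho)\log|X|+O(1)$ for $|X|\ge1$.
\item[(B)] $\cL\Lambda=0$ on $\bS\setminus\{P_0\}$, $\Lambda(X,1)=\chi(X)$, and $\Lambda-\rho\chi$ is bounded.
\item[(C)] $\cL(1/v)\ge0$ on $\bS\setminus\{P_0\}$, and $Y_\rho=(X_pY_v-X_vY_p)/\big(v(X_p^2+X_v^2)\big)$.
\end{itemize}
\end{lemma}

From now on a function of $(t,k)$ is viewed as a function of $(X,\rho)=(x/W,k/W)$ and of $\theta$. Local uniform convergence includes uniformity in $\theta$. We write $\widetilde u_k:=\log\tau^{(s)}_{W-k}$. By \eqref{gale2}, it solves \eqref{T} with the same $R_k$.

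\begin{proposition}\label{convu}
We have $u_k/W^2\to U$ locally uniformly in $\bS$ off the slit, and $\widetilde u_k/W^2\to\widetilde U$ locally uniformly in $\{s<\rho<1\}$.
\end{proposition}

\begin{proposition}\label{convL}
We have $\Lambda_k/W\to\Lambda$ locally uniformly in $\bS$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} from Propositions \ref{edge} and \ref{convL}]
The sequence $\Lambda_k$ is concave in $k$, and $\Lambda$ is differentiable in $\rho$. So $\lambda_k\to Y(X,\rho)$ when $k/W\to\rho\in(0,1)$. The cases $\rho=0$ and $\rho=1$ follow from the monotonicity of $\lambda_k$, the continuity of $Y$ and Proposition \ref{edge}. At $(X_*,1)$ monotonicity and continuity suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{phase}]
By Theorem \ref{main}, $Y$ is non-increasing in $\rho$, and the set of exponents converges to the interval $J+h_1-h_3$. This gives (i).

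The function $g:=-Y_\rho\ge0$ solves $g_{XX}+(v^2g)_{\rho\rho}=0$ on $\bS\setminus\{P_0\}$, by Lemma \ref{explicit}(B). It is not identically zero, so it is positive by the strong maximum principle. The limiting density is $1/g$, and (ii) follows from Lemma \ref{explicit}(C).

For (iii), the point $(X,\rho)$ tends to $P_0$, so that $v\to\infty$. By \eqref{fourier} below, up to $O(e^{-4\pi v})$ in the $C^1$ sense,
\[
X=4K_0(2\pi v)\sin(\pi c)\sin(2\pi p-\pi c),\qquad Y=4K_0(2\pi v)\sin(\pi b)\sin(2\pi p+\pi b).
\]
Since $K_0'/K_0\to-1$, we get $\nu\sim v\sin\pi c/(\sin\pi a\sin\pi b)$ and $\log(1/\|h\|)\sim2\pi v$.
\end{proof}

\subsection{A minimum principle}

On $\bS\setminus\{P_0\}$ the operator $\cL$ is elliptic with smooth coefficients. Supersolutions are understood in the viscosity sense \cite{CIL}. For continuous functions this is the same as the sense of distributions \cite{Ish}.

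\begin{lemma}\label{minp}
Let $d$ be lower semicontinuous and bounded below on $\bS$, with $\liminf d\ge0$ at each point of $\partial\bS$. Suppose that $\cL d\le0$ off $P_0$, and that $d$ is Lipschitz on some segment ending at $P_0$. Then $d\ge0$.
\end{lemma}

\begin{proof}
Suppose $\inf d<0$. Apply the strong minimum principle to $d+\varepsilon|X|$ on each half-strip and let $\varepsilon\to0$. This shows that the infimum is attained on $\{X=0\}$. By the same principle it is attained only at $P_0$.

Fix a large $v_0$. For some $\varepsilon>0$ we have $d-d(P_0)\ge\varepsilon/v$ on the curve $\{v=v_0\}$. The function $1/v$ is a subsolution which tends to $0$ at $P_0$, so the inequality holds on $\{v\ge v_0\}$. By the last bound in Lemma \ref{hodo}, this contradicts the Lipschitz assumption.
\end{proof}

\subsection{Proof of Proposition \ref{convu}}

\subsubsection*{A priori bounds}
We first claim that
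\begin{equation}\label{ahlfors}
R_k\le\frac{k(W-k)}{x^2}\le\frac1{4X^2}.
\end{equation}
This is Ahlfors' proof of the Schwarz lemma \cite{Ahl}. With $R_0=R_W=0$, equation \eqref{T} gives $\ddb\log R_k=-\delta^2R_k$. On a disc of centre $t_0$ and radius $r<|x_0|$, the function $g:=r^2(r^2-|t-t_0|^2)^{-2}$ satisfies $\ddb\log g=2g$. Let $A$ be the maximum of $R_k/(k(W-k)g)$ over $t$ and $k$. At a point where it is attained, $2Ag\le-\delta^2R_k\le2g$. So $A\le1$, which proves \eqref{ahlfors}.

By Proposition \ref{toda}, $u_k$ and $\widetilde u_k$ extend superharmonically to $t=0$. Let $\bar u_k$ be the average of $u_k$ over $\theta$, and set $U_W:=\bar u_k/W^2$. The average of $\widetilde u_k/W^2$ is $U_W+(\rho-s)|X|$. Both averages are concave in $X$. We have $U_W(X,0)=0$ and $U_W(X,1)=-c|X|$. So \eqref{ahlfors} gives, for $X\neq0$,
\begin{equation}\label{sandwich}
-c\rho|X|+\rho(1-\rho)\log(2|X|)\le U_W\le\rho I(X)-\rho^2\log(2|X|)+o(1).
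\end{equation}
For the upper bound we also used $u_1\le WI(X)+O(1)$. This holds because $e^{(2p-c)x}\varphi$ has mass $\mathsf g(p)\mathsf g(s)\mathsf g(c-p)$, and the high convolution powers of its normalization are uniformly bounded.

By \eqref{ahlfors} and \eqref{asymp} below, $u_k=-kc|x|+O(\log|x|)$ at infinity. So the Riesz measure of $u_k$ has mass $O(W)$. Moreover $u_k-\bar u_k$ is the convolution of this measure with a positive multiple of $-\log|1-e^{-|x|+\mathrm i\theta}|$. This kernel is integrable, bounded below and exponentially decaying. With \eqref{ahlfors} we obtain
\begin{equation}\label{theta}
u_k\ge\bar u_k-CW\ \text{ everywhere},\qquad u_k\le\bar u_k+C_\varepsilon\ \text{ for }|X|\ge\varepsilon .
\end{equation}

\subsubsection*{Convergence of the averages}
By \eqref{sandwich} and concavity in $X$, the $U_W$ are locally bounded and locally equi-Lipschitz in $X$. By \eqref{ahlfors} they are semiconcave in $\rho$ for $X\ne0$. So they are locally equicontinuous in $\bS$. Let $U_\infty$ be a subsequential limit, and set $d:=U_\infty-U$.

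Jensen's inequality and the convexity of the exponential give, in the sense of distributions in $X$ and off the slit,
\[
\tfrac14\partial_X^2U_W\le-\exp(\delta^2\bar u_k)\le-\tfrac14v^2\big(1+\delta^2\bar u_k-U_{\rho\rho}\big).
\]
In the limit this reads $\cL d\le0$. The same argument with $\widetilde u_k$ and $\widetilde U$ gives $\cL d\le0$ for $\rho>s$.

By \eqref{sandwich} and Lemma \ref{explicit}(A), $d$ is bounded below, and $\liminf d\ge0$ at the points of $\partial\bS$ with $X\neq0$. This extends to $X=0$, because the Lipschitz bound in $X$ is uniform in $\rho$. Lemma \ref{minp} now gives $d\ge0$.

Suppose $d\not\equiv0$, so that $d>0$ off $P_0$. Choose $A\ge1$ such that $v^2\ge\rho/A$ on $[1,2]\times[0,\frac18]$. On the rectangle $[1,2]\times[0,\frac1{8A}]$, the function
\[
\psi:=\rho\big(\tfrac18-(X-\tfrac32)^2\big)+A\rho^2
\]
satisfies $\cL\psi\ge0$. It is non-positive on the bottom side and on the vertical sides. So $d\ge\varepsilon\psi$ on the rectangle for some $\varepsilon>0$, and $d(\frac32,\rho)\ge\varepsilon\rho/8$. But the upper bound in \eqref{sandwich} and the definition of $U$ give $d(\frac32,\rho)\le C\rho^2\log(1/\rho)$ for small $\rho$. This contradiction shows that $U_W\to U$.

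\subsubsection*{The line $X=0$}
By \eqref{theta}, it only remains to bound $u_k$ from above near $(0,\rho_0)$, for $0<\rho_0<s$. Fix $\kappa>0$ with $2\kappa<\min(\rho_0,s-\rho_0)$. The Fourier transform of $\varphi$ at frequency $\zeta$ is $O((1+|\zeta|)^{-2s})$. So for $k\le(s-\kappa)W$, the entries in \eqref{wron} are of class $C^3$ near $t=0$ and bounded by $C^W$. Thus $u_k\le CW^2$ in this range, and \eqref{T} holds at $t=0$ as well.

Given $\eta>0$, consider on the box $\{|X|\le\varepsilon,\ |\rho-\rho_0|\le\kappa\}$ the function
\[
\psi:=U(0,\rho_0)+\eta+A(\rho-\rho_0)^2+3e^{2A}(\varepsilon^2-X^2).
\]
Take $A$ large, then $\varepsilon$ small, then $W$ large. Then $u_k/W^2\le\psi$ when $|\rho-\rho_0|\ge\kappa/2$ or $|X|=\varepsilon$. At an interior maximum of $u_k/W^2-\psi$ we would have $\ddb u_k+R_k\le-\frac32e^{2A}+e^{2A}<0$. So $u_k/W^2\le\psi$ on the box. We let $\varepsilon\to0$ and then $\eta\to0$.

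The statement on $\widetilde u_k$ follows by exchanging $c$ and $s$. Its limit is $\widetilde U$ for $X\ne0$ by \eqref{gale2}, hence also for $X=0$.\qed

\subsection{Proof of Proposition \ref{convL}}

In the variables $e^{-iX}f(i)$, the $i$-th row of $T$ has two non-zero entries, of moduli $|B_i|$ and $e^{-X}|1-B_i|$. For $k<W$, each $k\times k$ minor is zero or a single product of $k$ independent entries. Its $\kappa$-th moment is thus at most $\exp(k\kappa\chi+Ck\kappa^2)$, for small $\kappa>0$. Hence
\[
\Lambda_k\le\E\log\|\wedge^kT\|\le k\chi+Ck\kappa+\frac3\kappa\log\binom Wk .
\]
On the other hand $\E\log|\alpha B+\beta(1-B)|\ge\log\max(|\alpha|,|\beta|)-C$ for all $\alpha,\beta\in\C$. So $\Lambda_W=\E\log|\det T|\ge W\chi-C$, and $\Lambda_k\ge k\chi-C$ by concavity. Optimizing over $\kappa$, we get for $k<W$
\begin{equation}\label{Lbound}
-C/W\le\Lambda_k/W-\rho\chi(X)\le C\big(\rho(1-\rho)\big)^{1/3}.
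\end{equation}

Let $\Lambda^*$ and $\Lambda_*$ be the upper and lower limits of $\Lambda_k/W$, taken as $W\to\infty$ over converging $(X,\rho)$ and all $\theta$. By concavity they are locally Lipschitz in $\rho$. We claim that $\cL\Lambda^*\ge0$ and $\cL\Lambda_*\le0$ off $P_0$. Given the claim, \eqref{Lbound} and Lemma \ref{explicit}(B) allow us to apply Lemma \ref{minp} to $\Lambda-\Lambda^*$ and to $\Lambda_*-\Lambda$. This gives $\Lambda^*\le\Lambda\le\Lambda_*$, which is the proposition.

To prove the claim, fix $P\ne P_0$. If $P$ is on the slit, replace $u_k,U$ by $\widetilde u_k,\widetilde U$ in what follows. Near $P$ the coefficients $R_k$ are $C^1$, and the $\Lambda_k$ are bounded and subharmonic. So the non-generic points are removable, and \eqref{L} holds in the classical sense. For $\varepsilon$ of either sign, the function $w_k:=u_k+\varepsilon W\Lambda_k$ satisfies
\begin{equation}\label{convex}
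\ddb w_k+\exp(\delta^2w_k)=R_k\big(e^{y}-1-y\big)\ge0,\qquad y:=\varepsilon W\delta^2\Lambda_k .
\end{equation}
Let $\psi$ be smooth and suppose that $\Lambda^*-\psi$ has a strict local maximum at $P$. Fix $\varepsilon>0$. By Proposition \ref{convu}, along a subsequence, $w_k/W^2-U-\varepsilon\psi$ has local maxima at points tending to $P$. Evaluating \eqref{convex} there and passing to the limit gives
\[
\tfrac14(U+\varepsilon\psi)_{XX}+\exp\big((U+\varepsilon\psi)_{\rho\rho}\big)\ge0\quad\text{at }P.
\]
The left-hand side vanishes for $\varepsilon=0$, with derivative $\frac14\cL\psi(P)$. So $\cL\psi(P)\ge0$. The argument for $\Lambda_*$ is the same with $\varepsilon<0$.\qed

\section{Proof of Proposition \ref{toda}}\label{todasec}

\subsection{The result for inhomogeneous weights}

In this subsection the period $n$ is arbitrary. Take $n$-periodic exponents with
\begin{equation}\label{adm}
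\alpha_i>0,\qquad\beta_j>0,\qquad\alpha_i+\beta_j<1\qquad\text{for all }i,j.
\end{equation}
For $m\in\Z$, set
\[
w_m(L):=\prod_{i=1}^n|\ell_i|^{2\alpha_i}|r_i|^{2\beta_{i+m}},\qquad N_k^{[m]}(z):=\int_{\cU_k(z)}w_m|\Omega|^2 .
\]
We put $N_0^{[m]}:=1$ and $N_k:=N_k^{[0]}$.

In order one, $\ell_i=1/(1-\zeta_i)$ and $r_i=-\zeta_i/(1-\zeta_i)$ with $\zeta_i=f(i)/f(i-1)$. So $N_1^{[m]}$ is, up to a constant, the multiplicative convolution of the functions $|\zeta|^{2\beta_{i+m}}|1-\zeta|^{-2\alpha_i-2\beta_{i+m}}$. These are integrable for the Haar measure of $\C^*$ by \eqref{adm}. We fix a generic $z'$ and set $\kappa_m:=N_1^{[m]}(z')\in(0,\infty)$.

\begin{proposition}\label{inhom}
Let $0<k<n$, and suppose that $N_{k-1},N_k,N_{k+1}$ are finite for generic $z$. There are $C>0$ and $j\in\R$, depending only on $n$ and $k$, such that for generic $z=e^t$
\[
\ddb\log N_k=-C|z|^{j}\,\frac{\kappa_{k-1}}{\kappa_k}\,\frac{N_{k+1}N_{k-1}}{N_k^2}.
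\]
\end{proposition}

\subsection{Deducing Proposition \ref{toda} from the inhomogeneous case}

\subsubsection*{The masses}
Take $n=W$ and $\alpha_i=\beta_i=c/2$. Then $N_k=m_k^{(c)}$, all the $\kappa_m$ are equal, and $N_1\doteq\tau_1$. The Desnanot--Jacobi identity for \eqref{wron} reads $\tau_k\ddb\tau_k-|\partial\tau_k|^2=-\tau_{k+1}\tau_{k-1}$. By Proposition \ref{inhom} and induction, $\tau_k$ is a positive constant times a power of $|z|$ times $m_k^{(c)}$, for generic $z$.

The denominator in \eqref{mu} is bounded on the Grassmannian, locally uniformly in $z\in\C^*$. So $\tau_k$ is locally bounded away from zero, and \eqref{T} follows.

Next, $e^{cx}\varphi=|1-e^{-t}|^{-2c}$ differs from $\mathbf 1_{x>0}$ by an integrable function with exponential decay. So as $x\to+\infty$,
\begin{equation}\label{asymp}
e^{cx}\varphi^{*W}=\frac{(2x)^{W-1}}{(W-1)!}+(\text{polynomial of lower degree})+O(e^{-\varepsilon x})
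\end{equation}
for some $\varepsilon>0$. This expansion can be differentiated. To see it, split $\varphi$ into a smooth part and a compactly supported part. For large $x$, every non-zero term of $\varphi^{*W}$ contains a smooth factor.

Inserting \eqref{asymp} in \eqref{wron} gives $e^{cWx}\tau_W\to1$. Since $m_W^{(c)}\doteq|1-z|^{-2cW}$, we get $\tau_W=\varphi^W$. Finally, by \eqref{gale} the two sides of the second identity in \eqref{gale2} have a ratio of the form $C_k|z|^{j_k}$. The logarithms of both sides solve \eqref{T}, so the logarithm of this ratio is affine in $k$. It vanishes for $k=0$ and $k=W$, hence for all $k$.

\subsubsection*{The Lyapunov exponents}
We express \eqref{Lk} through polygons of period $W+1$. Let $1\le k\le W$, $f\in\cU_k(z)$ and $f'=Tf$. Let $F$ be the polygon with monodromy $z$ of which one period is
\[
f(0),\ f'(1),\dots,f'(k),\ f(k),\dots,f(W-1).
\]
This is the knot insertion of spline theory \cite{Boe}. We index $F$ so that $F(0)=f'(k)$. Then
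\[
\Delta_0(F)=\Delta_k(f'),\qquad D_0(F)=D_k(f)\prod_{j=1}^kB_j,\qquad D_1(F)=D_k(f)\prod_{j=1}^k(1-B_j).
\]
Every other minor of $F$ involves a vertex of $f$. By row operations it equals a minor of $f$ times a monomial. The monomial has a factor $B_j$ for each $f'(j)$ to the right of that vertex, and a factor $1-B_j$ for each $f'(j)$ to its left. With $\mathsf m:=\prod_{j=1}^kB_j^{k-j}(1-B_j)^{j-1}$, we obtain
\[
\prod_{i\ne0}\Delta_i(F)\doteq\mathsf m\prod_i\Delta_i(f),\qquad\prod_{i\ne0,1}D_i(F)\doteq\mathsf m\prod_{i\ne k}D_i(f).
\]

The map $(f(1),\dots,f(k-1),B_1,\dots,B_k)\mapsto(f'(1),\dots,f'(k))$ has Jacobian $\pm\mathsf mD_k(f)$. Indeed, in the basis $\nabla f(1),\dots,\nabla f(k)$ its differential splits into $k$ blocks. The $l$-th block has determinant $\pm\prod_{j<l}B_j\prod_{j>l}(1-B_j)$. So the map is generically finite, and
\[
\Omega(F)\doteq\frac{D_k(f)}{\Delta_0(F)}\,\Omega(f)\,\dd B_1\cdots\dd B_k .
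\]
Using $a+b+c=1$, these identities give
\begin{equation}\label{knot}
|r_0(F)|^{2b}|\ell_1(F)|^{2a}\prod_i|\ell_i(F)r_i(F)|^c\,|\Omega(F)|^2\doteq\mu_k\otimes\Beta(a,b)^{\otimes k}.
\end{equation}

Now take $n=W+1$, $\alpha_1=c/2+a+\eta$, $\beta_0=c/2+b$, and all other exponents equal to $c/2$. Denote the corresponding $N_k$ by $N_k^\eta$. By \eqref{knot}, $N^0_k\doteq\tau_k$ and
\[
\frac{N_k^\eta}{N_k^0}=\E\left|\frac{\Delta_k(Tf)}{D_k(f)\prod_{j\le k}(1-B_j)}\right|^{2\eta}.
\]
This is finite for small $|\eta|$, since the conditions for convergence are open. We have $|\Delta_k/D_k|=|r_k|$ and $\prod_i|r_i/\ell_i|=|z|^k$. The translation invariance of $\mu_k$ and \eqref{Lk} then give
\begin{equation}\label{deriv}
\tfrac12\partial_\eta\log N_k^\eta\big|_{\eta=0}=\Lambda_k+\frac{1}{2W}\big(\partial_c\log m_k^{(c)}+kx\big)-k\,\E\log|1-B| .
\end{equation}
This also holds for $k=0$.

For small $\eta<0$, condition \eqref{adm} is satisfied. The two special exponents belong to the same site in $w_m$ only if $m\equiv W$ modulo $W+1$. Since convolution is commutative, $\kappa_0=\dots=\kappa_{W-1}$. So for $0<k<W$, the coefficient in Proposition \ref{inhom} does not depend on $\eta$. Differentiating at $\eta=0^-$, we see that the left-hand side of \eqref{deriv} solves \eqref{L}. In the same way $\partial_c\log m_k^{(c)}$ solves \eqref{L}, and so do $kx$ and $k$. Hence $\Lambda_k$ solves \eqref{L}.\qed

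\subsection{Factorization of difference operators}

Let $K=k_1+k_2$ with $k_1,k_2\le n$. Consider the pairs $(M,E)$, where $E\subset\C^K$ has dimension $k_1$ and $M$ acts as $z_1$ on $E$ and as $z_2$ on $\C^K/E$. They form an affine bundle over the Grassmannian, modelled on its cotangent bundle. So they carry an invariant volume form $\dd N\,\dd E$, where $N$ is the off-diagonal block of $M$.

Let $\cY_{k_1,k_2}(z_1,z_2)$ be the quotient by $\GL_K$ of the set of triples $(f,M,E)$, where $f$ is a polygon of order $K$ with monodromy $M$. Its points are pairs $(L,E)$ with $E\subset\ker L$. It is smooth and irreducible, because $f(1),\dots,f(n)$ are subject to open conditions only. It has the volume form
\[
\Omega_\cY:=\frac{\dd f(1)\cdots\dd f(n)\,\dd N\,\dd E}{\Delta_1\cdots\Delta_n\,\dd\GL_K}.
\]

\begin{lemma}\label{factor}
The map $(L_1,L_2)\mapsto(L_2L_1,\ker L_1)$ identifies $\cU_{k_1}(z_1)\times\cU_{k_2}(z_2)$ with a dense open subset of $\cY_{k_1,k_2}(z_1,z_2)$, and
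\begin{equation}\label{prod}
\int_{\cY_{k_1,k_2}(z_1,z_2)}w_m|\Omega_\cY|^2\doteq N_{k_1}^{[m+k_2]}(z_1)\,N_{k_2}^{[m]}(z_2).
\end{equation}
If $z_1\ne z_2$, replacing $E$ by the other eigenspace identifies $\cY_{k_1,k_2}(z_1,z_2)$ with $\cY_{k_2,k_1}(z_2,z_1)$, and preserves $\Omega_\cY$ up to sign.
\end{lemma}

\begin{proof}
Let $E$ be spanned by the first $k_1$ basis vectors and write $f=(f_1,f_2)$, so that $f_2(i+n)=f_1(i)N+z_2f_2(i)$. Suppose that the minors of $f_1$ are non-zero, and let $L_1$ be its operator. Then $L=L_2L_1$, where $L_2$ is the operator of $g:=L_1f_2$. This proves the first claim.

Let $\pi_1:=\prod_i\ell_i(L_1)$. Applying $L_1$ to the last $k_2$ rows of each minor gives
\[
\pi_1^{k_2}\prod\Delta_i(f)\doteq\prod\Delta_i(f_1)\prod\Delta_i(g).
\]
For each column $y$ of $f_2$ we make two changes of variables. First we replace the corresponding column of $N$ by $y(n+1),\dots,y(n+k_1)$, with Jacobian $\Delta_{k_1}(f_1)$. Then we replace $y(k_1+1),\dots,y(k_1+n)$ by the values of $L_1y$, with Jacobian $\pi_1$.

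The remaining variables $y(1),\dots,y(k_1)$ parametrize the orbit of the unipotent group $y\mapsto y+f_1u$, again with Jacobian $\Delta_{k_1}(f_1)$. So modulo this group $\dd f_2\,\dd N\doteq\pi_1^{-k_2}\dd g$, and $\Omega_\cY\doteq\Omega(L_1)\wedge\Omega(L_2)$. Since $\ell_i(L)=\ell_i(L_2)\ell_i(L_1)$ and $r_i(L)=r_i(L_2)r_{i-k_2}(L_1)$, we get \eqref{prod}.

For the last claim, let $E'$ be the other eigenspace. At $N=0$ we have $\dd N\,\dd E=\pm(z_1-z_2)^{k_1k_2}\dd E'\,\dd E$, which is symmetric up to sign. The general case follows by invariance.
\end{proof}

\subsection{Proof of Proposition \ref{inhom}}

We need a lemma on periods, which is proved in Appendix \ref{appA}. On a complex manifold of dimension $d$, write $\langle\omega,\omega'\rangle:=\mathrm i^{d^2}\int\omega\wedge\overline{\omega'}$.

Let $(\cY_\varepsilon)$, for $\varepsilon$ near $0\in\C$, be a smooth algebraic family of quasi-projective varieties of dimension $d$. Let $\omega_\varepsilon$ be a relative algebraic $d$-form with $G(\varepsilon):=\langle\omega_\varepsilon,\omega_\varepsilon\rangle<\infty$. Let $\dot\omega$ be the Lie derivative of $\omega$ along a smooth $(1,0)$ lift of $\partial_\varepsilon$, restricted to $\cY_0$. It is closed, and its cohomology class does not depend on the lift.

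\begin{lemma}\label{periods}
Suppose that some finite \'etale cover of a fibrewise dense Zariski open subset of the family is the complement of a relative normal crossing divisor in a smooth projective family. Let $\cS\subset\cY_0$ be a closed subvariety of codimension at least two.
\begin{itemize}
\item[(A)] $\omega_0$ is cohomologous on $\cY_0$ to a closed form $\omega^{\mathrm c}$ with compact support, and $\langle\omega_0,\omega^{\mathrm c}\rangle=G(0)$.
\item[(B)] $\dot\omega$ is cohomologous on $\cY_0$ to a closed form $\dot\omega^{\mathrm c}$ with compact support disjoint from $\cS$, and $\langle\dot\omega,\dot\omega^{\mathrm c}\rangle=\partial_\varepsilon\bar\partial_\varepsilon G(0)$.
\end{itemize}
\end{lemma}

\subsubsection*{Shifting the exponents}
Lemma \ref{factor} with $(k_1,k_2)=(k,1)$ gives $N_k^{[m+1]}\kappa_m\doteq N_k^{[m]}\kappa_{m+k}$. Hence
\begin{equation}\label{shift}
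N_k^{[m]}\doteq\frac{\kappa_m\cdots\kappa_{m+k-1}}{\kappa_0\cdots\kappa_{k-1}}\,N_k,
\end{equation}
and likewise for $k\pm1$. In particular all these integrals are finite. Here and below, the factors hidden in $\doteq$ come from volume forms and do not depend on the exponents.

\subsubsection*{A family with an involution}
By continuity we may assume that the exponents are rational, with denominator $q$. Let $\cY_\varepsilon$ be the \'etale cover of $\cY_{k,k}(z+\varepsilon,z-\varepsilon)$ defined by $\mathsf y^q=\prod\ell_i^{q\alpha_i}r_i^{q\beta_i}$, and set $\omega:=\mathsf y\,\Omega_\cY$.

For generic $z$ the hypothesis of Lemma \ref{periods} holds. To see this, take the product of the analogous covers of $\cU_k(z+\varepsilon)$ and $\cU_k(z-\varepsilon)$, and compactify each factor. By Lemma \ref{factor}, $G$ is even and $G(\varepsilon)\doteq N_k^{[k]}(z+\varepsilon)N_k(z-\varepsilon)$. With \eqref{shift}, this gives
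\begin{equation}\label{G2}
\partial_\varepsilon\bar\partial_\varepsilon G(0)=2\,G(0)\,\partial_z\bar\partial_z\log N_k .
\end{equation}

Write $M=z+A$, so that $A^2=\varepsilon^2$. In $\cY_0$, let $\cD$ be the locus where $A$ has rank $k-1$, and $\cS$ the locus where its rank is smaller. The latter is empty or has codimension four. Off $\cD\cup\cS$, the map
\[
\iota:(f,A,E,\varepsilon)\mapsto(f,A,\operatorname{im}(A-\varepsilon),-\varepsilon)
\]
is a holomorphic involution of the total space. It fixes $\cY_0\setminus(\cD\cup\cS)$ pointwise. By Lemma \ref{factor} it preserves $\omega$ up to sign, and the sign is $+$ because of these fixed points.

Let $\partial^\iota$ be the lift of $\partial_\varepsilon$ along $\cY_0\setminus(\cD\cup\cS)$ which is odd under $\iota$. The Lie derivative of $\omega$ along $\partial^\iota$ vanishes. If $\partial^{\mathrm{sm}}$ is the smooth lift which defines $\dot\omega$, Cartan's formula gives
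\begin{equation}\label{exact}
\dot\omega=\dd\vartheta\quad\text{on }\cY_0\setminus(\cD\cup\cS),\qquad\vartheta:=(\partial^{\mathrm{sm}}-\partial^\iota)\lrcorner\,\omega_0 .
\end{equation}

\subsubsection*{The residue}
On $\cD$, the space $E$ is subject only to $\operatorname{im}A\subset E\subset\ker A$. So forgetting $E$ defines a $\mathbb P^1$-bundle $\mathrm{pr}:\cD\to\cZ$. If we attach to each point of $\cZ$ the space $\ker A$, then $\cZ$ becomes the $q$-fold cover of a dense open subset of $\cY_{k+1,k-1}(z,z)$.

We describe a neighbourhood of a fibre. Choose $k-1$ vectors $e_j$ such that the $e_j,Ae_j$ are independent. Choose $k-1$ covectors $e_j^*$ such that the $e_j^*,e_j^*A$ restrict to a basis of the dual of their span. Since $A^2=\varepsilon^2$, this span and the common kernel of the covectors are complementary $A$-invariant subspaces. They depend holomorphically on $A$.

On the first subspace, $E$ is determined by $A$ and $\varepsilon$. The second one is a plane, in which $E$ is a line. So the family is locally the product of a ball with the family of pairs $(A,E)$ for $k=1$.

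For $k=1$, let $E$ be spanned by $(1,y)^\top$. In the basis $(1,y)^\top,(0,1)^\top$ we have $A=\left(\begin{smallmatrix}\varepsilon&\sigma\\0&-\varepsilon\end{smallmatrix}\right)$, and the volume form is $\dd\sigma\,\dd y$. In these coordinates
\[
\cD=\{\sigma=\varepsilon=0\},\qquad\iota(y,\sigma,\varepsilon)=(y-2\varepsilon/\sigma,\sigma,-\varepsilon),\qquad\partial^\iota=\partial_\varepsilon+\sigma^{-1}\partial_y .
\]
The central fibre is $T^*\mathbb P^1$, so the normal bundle of $\cD$ has degree $-2$ on the fibres of $\mathrm{pr}$.

We see that $\vartheta$ has a logarithmic pole along $\cD$. Its residue is $\mathrm{pr}^*\omega_\cZ$, for a nowhere vanishing holomorphic volume form $\omega_\cZ$ on $\cZ$. The involution does not move $f$ or $M$, and it commutes with $\GL_{2k}$. So taking the residue only replaces the factor $\dd N\,\dd E$ in $\omega$ by an invariant volume form on the conjugacy class of square-zero matrices of rank $k-1$. Such a form is unique up to a constant. Hence $\omega_\cZ$ is a universal constant times the form $\mathsf y\,\Omega_\cY$ of $\cY_{k+1,k-1}(z,z)$. By \eqref{prod},
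\begin{equation}\label{Z}
\langle\omega_\cZ,\omega_\cZ\rangle\doteq N_{k+1}^{[k-1]}(z)\,N_{k-1}(z)<\infty .
\end{equation}

\subsubsection*{A self-intersection}
We work on $\cY_0\setminus\cS$, where $\cD$ is a smooth closed hypersurface. By \eqref{exact} and the residue formula, the class of $\dot\omega$ is $\pm2\pi\mathrm i$ times the Gysin image of $\mathrm{pr}^*\omega_\cZ$.

By Lemma \ref{periods}(A), applied to the constant family $\cZ$, we may replace $\omega_\cZ$ by a compactly supported form $\omega_\cZ^{\mathrm c}$. The map $\mathrm{pr}$ is proper. So multiplying $\pm2\pi\mathrm i\,\mathrm{pr}^*\omega_\cZ^{\mathrm c}$ by a Thom form of $\cD$ gives a closed compactly supported form $\Theta$ which is cohomologous to $\dot\omega$.

Both $\dot\omega-\Theta$ and $\dot\omega^{\mathrm c}-\Theta$ are exact on $\cY_0\setminus\cS$. Lemma \ref{periods}(B) and two applications of Stokes' theorem give
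\[
\partial_\varepsilon\bar\partial_\varepsilon G(0)=\langle\dot\omega,\dot\omega^{\mathrm c}\rangle=\langle\Theta,\dot\omega^{\mathrm c}\rangle=\langle\Theta,\Theta\rangle=-8\pi^2\langle\omega_\cZ,\omega_\cZ\rangle .
\]
The last equality holds because the Thom class restricts on $\cD$ to the Euler class of the normal bundle. Combining this with \eqref{G2}, \eqref{Z} and \eqref{shift} proves the proposition. The finitely many values of $z$ excluded because of the cover are recovered by continuity.\qed

\appendix

\section{Proof of Lemma \ref{periods}}\label{appA}

Let $\mathcal V_\varepsilon$ be the cover and $\overline{\mathcal V}_\varepsilon$ its compactification. The pull-back of $\omega_\varepsilon$ is square integrable, so it extends holomorphically to $\overline{\mathcal V}_\varepsilon$. It vanishes on the boundary divisor for reasons of dimension.

Integration of $\omega_\varepsilon$ over semi-algebraic relative cycles therefore defines a class
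\[
\omega_\varepsilon^{\mathrm c}\in H^d(\overline{\mathcal V}_\varepsilon,\overline{\mathcal V}_\varepsilon\setminus\mathcal V_\varepsilon)=H^d_c(\mathcal V_\varepsilon).
\]
Its image in $H^d(\overline{\mathcal V}_\varepsilon)$ is the class of $\omega_\varepsilon$. So $\langle\omega_\varepsilon,\omega_\varepsilon^{\mathrm c}\rangle$ is $G(\varepsilon)$ times the degree of the cover.

The groups $H^d(\mathcal V_\varepsilon)$ and $H^d_c(\mathcal V_\varepsilon)$ form local systems, and the pairing between them is flat. Derivatives are computed with a smooth $(1,0)$ lift of $\partial_\varepsilon$ which is tangent to the boundary divisor. The Lie derivative of $\omega$ along the conjugate lift vanishes on the fibres. So $\omega_\varepsilon$ and $\omega_\varepsilon^{\mathrm c}$ are holomorphic sections. If $\dot\omega^{\mathrm c}$ is the derivative of the latter at $0$, then $\langle\dot\omega,\dot\omega^{\mathrm c}\rangle$ is $\partial_\varepsilon\bar\partial_\varepsilon G(0)$ times the degree.

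The class $\dot\omega^{\mathrm c}$ is given by integrating a form of types $(d,0)$ and $(d-1,1)$. Such a form vanishes on every complex subvariety of dimension at most $d-2$. So $\dot\omega^{\mathrm c}$ restricts to zero in the compactly supported cohomology of the preimage of $\cS$. By the exact sequence of this closed subset, it has a representative whose support avoids that preimage.

We push both classes forward to $\cY_\varepsilon$ and divide by the degree. A compact semi-algebraic cycle of $\cY_\varepsilon$ pulls back to a relative cycle of $\overline{\mathcal V}_\varepsilon$. So $\omega_\varepsilon^{\mathrm c}$ and $\omega_\varepsilon$ have the same periods on $\cY_\varepsilon$. Transporting a compact cycle of $\cY_0$ to the nearby fibres and differentiating, we see that the same holds for $\dot\omega^{\mathrm c}$ and $\dot\omega$.\qed

\section{Proof of Lemmas \ref{hodo} and \ref{explicit}}\label{appB}

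\subsection*{The change of variables}
Poisson summation gives
\begin{equation}\label{fourier}
\begin{split}
V(y,v)&=C-\log v+2\sum_{m\ge1}K_0(2\pi mv)\cos2\pi my,\\
S(y,v)&=y+2v\sum_{m\ge1}K_1(2\pi mv)\sin2\pi my .
\end{split}
\end{equation}
So $(X,\rho)=P_0+O(e^{-2v})$ as $v\to\infty$. Since $S_y>0$ and $S(y+1,v)=S(y,v)+1$, we have $0<\rho<1$. For $y\notin\Z$ we have $S(y,0)=\lfloor y\rfloor+\frac12$. So at $v=0$, $\rho$ equals $0$ on $(0,c)$ and $1$ on $(c,1)$. At the two remaining points $|X|\to\infty$.

The relations between $V$ and $S$ give $\rho_v=vX_p$ and $\rho_p=-vX_v$. The Jacobian of the map is therefore $\mathcal J:=v(X_p^2+X_v^2)$.

The function $-V_v=\frac v2\sum_nr_n^{-3}$ is a mixture of heat kernels on $\R/\Z$. So it has a negative derivative in $y\in(0,\frac12)$. Integrating from $v$ to $\infty$, we see that the same is true of $V$. Hence each of $X$ and $X_v$ vanishes exactly on the lines $p=\frac c2$ and $p=\frac{c+1}2$. We have $X_p>0$ on the first line and $X_p<0$ on the second, so $\mathcal J>0$ everywhere.

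Along the first line $\rho$ increases from $0$ to $s$. Along the second it decreases from $1$ to $s$. So the map is a proper local diffeomorphism into $\bS\setminus\{P_0\}$, and each point with $X=0$ has one preimage. It is thus a diffeomorphism.

Near the two boundary arcs the map is analytic in $(p,v^2)$, with Jacobian $X_p^2/2$ at $v=0$. This is non-zero, because $V(\cdot,0)$ is strictly convex on $(0,1)$. At these points $\partial_\rho(v^2)=2/X_p$. Lemma \ref{hodo} is proved.

\subsection*{The limiting equations}
Inverting the differential gives
\begin{equation}\label{inverse}
p_X=vX_p/\mathcal J=vv_\rho,\qquad p_\rho=-X_v/\mathcal J=-v_X/v .
\end{equation}
The formula for $Y_\rho$ follows. Equating the mixed derivatives of $p$ gives $v\,\cL v=v_X^2-v^2v_\rho^2$. So $\cL(1/v)=(v_X^2+3v^2v_\rho^2)/v^3\ge0$, which proves (C).

For (A), lift $p$ to $(\frac{c-1}2,\frac{c+1}2)$ off the slit. The minimum defining $I$ is attained at $p(X,0)$, so $I'=c-2p(X,0)$. By \eqref{inverse} we get first $U_{X\rho}=c-2p$, and then $U_{XX}=-v^2$. The function $U$ is even in $X$, and $U_X(0^\pm,\rho)=\mp(\rho-s)$ for $\rho>s$. So $\widetilde U$ is $C^1$ across the slit. It is then smooth there, since its second derivatives are.

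As $X\to+\infty$, the distance $r$ from $(p,v)$ to $(c,0)$ tends to $0$, and
\[
X=\frac1{2r}+O(1),\qquad\rho=\frac12\Big(1+\frac{p-c}r\Big)+O(v^2).
\]
So $v^2\sim\rho(1-\rho)/X^2$, uniformly in $\rho$. Also $\mathsf g(p)\mathsf g(s)\mathsf g(c-p)\sim(c-p)^{-1}$ as $p\to c$, which gives $I(X)+cX=1+\log(2X)+o(1)$. This proves the stated expansion of $U$. Since
\[
\int_0^1(1-\sigma)\log\frac{\sigma(1-\sigma)}{4X^2}\,\dd\sigma=-1-\log(2X),
\]
we also get $U(X,1)+cX\to0$. But $U_{XX}(X,1)=0$ for $X>0$, so $U(X,1)=-c|X|$.

For (B), set $Q:=S_1-S_3-1$. Then $Q_v=vY_p$ and $Q_p=-vY_v$. With \eqref{inverse} these become $Q_\rho=Y_X$ and $Q_X=-v^2Y_\rho$. Since $Q(X,0)=0$, we get $\Lambda_X=Q$ and $\cL\Lambda=0$. As $Q$ is bounded, $\Lambda$ is Lipschitz in $X$, and hence continuous also at $(X_*,1)$.

On the line $\rho=1$ we have $Q=0$ for $X>X_*$ and $Q=-1$ for $X<X_*$. As $X\to+\infty$, $Y$ tends to $V(c)-V(a)=\E\log|B|$, uniformly in $\rho$. Since $X_*=\E\log|1-B|-\E\log|B|$, we conclude that $\Lambda(X,1)=\chi(X)$. Finally $X+Y=V_2-V_3$ stays bounded as $X\to-\infty$, so $\Lambda-\rho\chi$ is bounded.\qed

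\begin{thebibliography}{99}

\bibitem{Ahl} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938).

\bibitem{BRS} M. Bal\'azs, F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{Large deviations and wandering exponent for random walk in a dynamic beta environment}, Ann. Probab. 47 (2019).

\bibitem{BC} G. Barraquand and I. Corwin, \emph{Random-walk in Beta-distributed random environment}, Probab. Theory Related Fields 167 (2017).

\bibitem{BL} G. Barraquand and P. Le Doussal, \emph{A stationary model of non-intersecting directed polymers}, J. Phys. A 56 (2023).

\bibitem{Boe} W. Boehm, \emph{Inserting new knots into B-spline curves}, Computer-Aided Design 12 (1980).

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{DL} A. De Luca and P. Le Doussal, \emph{Free energy distribution for two non-crossing directed polymers on the cylinder}, arXiv:2611.23981.

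\bibitem{DKO} S. Derkachov, V. Kazakov and E. Olivucci, \emph{Basso--Dixon correlators in two-dimensional fishnet CFT}, arXiv:1811.10623.

\bibitem{DKLNP} C. Duhr, A. Klemm, F. Loebbert, C. Nega and F. Porkert, \emph{The Basso--Dixon formula and Calabi--Yau geometry}, arXiv:2310.08625.

\bibitem{EW} J.-P. Eckmann and C. E. Wayne, \emph{Liapunov spectra for infinite chains of nonlinear oscillators}, J. Stat. Phys. 50 (1988).

\bibitem{EK} T. Emig and M. Kardar, \emph{Probability distributions of line lattices in random media from the 1D Bose gas}, Nuclear Phys. B 604 (2001).

\bibitem{For} P. J. Forrester, \emph{Lyapunov exponents for products of complex Gaussian random matrices}, arXiv:1206.2001.

\bibitem{GW} R. Gade and F. Wegner, \emph{The $n=0$ replica limit of $U(n)$ and $U(n)/SO(n)$ models}, Nuclear Phys. B 360 (1991).

\bibitem{Gra} A. Grabsch, \emph{Exact Lyapunov spectrum and localization length of the multichannel disordered Schr\"odinger equation}, arXiv:2611.34455.

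\bibitem{Ish} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995).

\bibitem{KGM} J. F. Karcher, I. A. Gruzberg and A. D. Mirlin, \emph{Metal-insulator transition in a 2D system of chiral unitary class}, arXiv:2210.03131.

\bibitem{Kar} M. Kardar, \emph{Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities}, Nuclear Phys. B 290 (1987).

\bibitem{KOPM} E. J. K\"onig, P. M. Ostrovsky, I. V. Protopopov and A. D. Mirlin, \emph{Metal-insulator transition in two-dimensional random fermion systems of chiral symmetry classes}, Phys. Rev. B 85 (2012).

\bibitem{LS} F. Loebbert and S. F. Stawinski, \emph{Conformal four-point integrals: recursive structure, Toda equations and double copy}, arXiv:2408.15331.

\bibitem{MTW} J. Marklof, Y. Tourigny and L. Wolowski, \emph{Explicit invariant measures for products of random matrices}, arXiv:math-ph/0507069.

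\bibitem{MDH} O. Motrunich, K. Damle and D. A. Huse, \emph{Particle-hole symmetric localization in two dimensions}, Phys. Rev. B 65 (2002).

\bibitem{MSK} S. Mu, A. A. Saberi and M. Kardar, \emph{A spectral route to directed-polymer glasses}, arXiv:2608.03730.

\bibitem{New} C. M. Newman, \emph{The distribution of Lyapunov exponents: exact results for random matrices}, Comm. Math. Phys. 103 (1986).

\bibitem{OV} H. Ooguri and C. Vafa, \emph{Summing up Dirichlet instantons}, Phys. Rev. Lett. 77 (1996).

\bibitem{Rue} D. Ruelle, \emph{Large volume limit of the distribution of characteristic exponents in turbulence}, Comm. Math. Phys. 87 (1982).

\bibitem{War} R. S. Ward, \emph{Einstein--Weyl spaces and $SU(\infty)$ Toda fields}, Classical Quantum Gravity 7 (1990).

\bibitem{Xiao} Z. Xiao, K. Kawabata, X. Luo, T. Ohtsuki and R. Shindou, \emph{Anisotropic topological Anderson transitions in chiral symmetry classes}, arXiv:2211.09999.

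\end{thebibliography}

\end{document}
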